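\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{On Yang--Mills fields whose \\ curvature is square integrable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study connections with square integrable curvature on a domain in $\R^n$, $n \ge 4$. We first show that a Coulomb gauge exists whenever the curvature is small in the natural Morrey norm, assuming only that the connection form is in $L^2$. It follows that in every dimension, stationary Yang--Mills fields are smooth outside a closed set of zero $(n-4)$-dimensional measure, and minimizers are smooth outside a set of dimension at most $n-5$. We then extend Uhlenbeck's removable singularity theorem to all closed sets of zero $(n-2)$-dimensional measure, which is best possible.
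\end{abstract}

\section{Introduction}

Let $\Omega \subset \R^n$, $n \ge 4$, be a domain and $G \subset U(N)$ be a compact group with Lie algebra $\mathfrak g$. By an {\em $L^2$ connection}, we mean a $\mathfrak g$-valued 1-form $A \in L^2_{\loc}(\Omega)$ whose curvature
$$
F = F_A = dA + A \wedge A,
$$
computed in the sense of distributions, also belongs to $L^2_{\loc}(\Omega)$. Gauge transformations $g \in W^{1,2}_{\loc}(\Omega, G)$ act by $A^g = g^{-1}Ag + g^{-1}dg$. We say that $A$ is a {\em Yang--Mills field} if
\begin{equation}
\label{eq:ym}
\int_\Omega \langle F, \, d\varphi + A \wedge \varphi + \varphi \wedge A \rangle = 0
\end{equation}
for all smooth compactly supported $\mathfrak g$-valued 1-forms $\varphi$. It is {\em stationary} if in addition
\begin{equation}
\label{eq:stationary}
\int_\Omega \Bigl ( |F|^2 \dv X - 4 \sum_{i,j,k} \langle F_{ik}, F_{jk} \rangle \, \partial_i X^j \Bigr ) = 0, \qquad X \in C_c^\infty(\Omega, \R^n).
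\end{equation}
Here $|F|^2 = \sum_{i,j} |F_{ij}|^2$. Finally, $A$ is a {\em minimizer} if the action $\int |F|^2$ cannot be decreased, within the class of $L^2$ connections, by changing $A$ on a compact set. Varying $A$ and the coordinates shows that minimizers are stationary Yang--Mills fields.

This paper treats two questions about such fields: how large can their singular sets be, and which singular sets are removable?

\subsection{Partial regularity}

A point of $\Omega$ is {\em regular} if $A$ is gauge equivalent to a smooth connection in a neighbourhood of it. The remaining points form a relatively closed set $S$. Our first result is the gauge-theoretic counterpart of Bethuel's theorem \cite{Be} on stationary harmonic maps:

\begin{theorem}
\label{stationary-thm}
The singular set of a stationary Yang--Mills field satisfies $\HH^{n-4}(S) = 0$. If $A$ is any Yang--Mills field with $F \in L^{n/2}_{\loc}$, then $S$ is empty.
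\end{theorem}

For minimizers, we obtain the counterpart of the theorem of Schoen and Uhlenbeck \cite{SU}:

\begin{theorem}
\label{minimizer-thm}
If $n \ge 5$, the singular set of a minimizer has Hausdorff dimension at most $n-5$.
\end{theorem}

Theorem \ref{stationary-thm} was previously known under additional hypotheses on $A$. Uhlenbeck \cite{U2} treated connections in $W^{1,n/2}$. Meyer and Rivi\`ere \cite{MR} considered connections in $W^{1,2} \cap L^4$, and assumed that these can be approximated by smooth connections whose curvature is small in a Morrey norm. Tao and Tian \cite{TT} assumed that $A$ is already smooth outside a closed set of locally finite $\HH^{n-4}$ measure.

To solve the Yang--Mills Plateau problem, Petrache and Rivi\`ere \cite{PR1, PR2} introduced {\em weak connections}. These are $L^2$ connections which are gauge equivalent to Sobolev connections on almost every four-dimensional slice. For $n = 5$, they showed that minimizers in this class have isolated singularities. Also for $n = 5$, Caniato and Rivi\`ere \cite{CR} proved partial regularity for stationary weak connections. To our knowledge, both regularity questions have remained open for $n \ge 6$, and without the slicing condition, even for $n = 4$.

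\subsection{Removable sets}

Let $E \subset \Omega$ be relatively closed. Consider a smooth Yang--Mills connection on a principal $G$-bundle over $\Omega \setminus E$. We say that it {\em extends} to a larger open set if it is isomorphic to the restriction of a smooth connection on a bundle over that set. We put $F = 0$ on $E$.

\begin{theorem}
\label{removability-thm}
Suppose that $\HH^{n-2}(E) = 0$ and $A$ is a smooth Yang--Mills connection over $\Omega \setminus E$.

{\em (i)} If $F \in L^{n/2}_{\loc}(\Omega)$, then $A$ extends to $\Omega$.

{\em (ii)} If $F \in L^2_{\loc}(\Omega)$ satisfies {\em (\ref{eq:stationary})}, then $A$ extends to $\Omega \setminus S$, where $S \subset E$ is relatively closed and $\HH^{n-4}(S) = 0$.
\end{theorem}

In particular, closed sets of zero area are removable for fields of finite action in dimension four. When $E$ is a point, (i) is due to Uhlenbeck \cite{U1} for $n = 4$ and to Sibner \cite{Si} in higher dimensions. Part (ii) was proved in \cite{TT} for sets of locally finite $\HH^{n-4}$ measure. A familiar example shows that the exponent $n-2$ cannot be improved:

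\begin{lemma}
The plane $E = \{x_1 = x_2 = 0\}$ is not removable, even for flat $U(1)$ connections.
\end{lemma}

\begin{proof}
Let $\theta = \arg(x_1 + ix_2)$ and $A = \frac{i}{2} \, d\theta$. Then $F = 0$, while arbitrarily small loops near any point of $E$ have holonomy $-1$. This is impossible for a connection which is smooth near that point.
\end{proof}

For sets of finite measure, holonomy turns out to be the only obstruction. Suppose that $E$ has locally finite $\HH^{n-2}$ measure. By Eilenberg's inequality \cite{Ma}, almost every affine 2-plane meets $E$ in a discrete set. We say that $A$ has {\em trivial limit holonomy} if for almost every plane and every point $p \in E$ in that plane, the holonomy around the circle in the plane with centre $p$ and radius $r$ tends to $1$ as $r \to 0$.

\begin{theorem}
\label{holonomy-thm}
If $E$ has locally finite $\HH^{n-2}$ measure, then under the hypotheses on $A$ in either part of Theorem \ref{removability-thm}, the conclusion of that part holds if and only if $A$ has trivial limit holonomy. This is always the case when $E$ is purely $(n-2)$-unrectifiable.
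\end{theorem}

For a smooth surface $E$ in a four-manifold, the holonomy criterion is due to Sibner and Sibner \cite{SS}. See also R\aa de \cite{Ra} and Shevchishin \cite{Sh}.

\subsection{Coulomb gauges}

For a function $f$ on the unit cube $Q = [0,1]^n$, we write
$$
\| f \|_p = \sup_{x \in Q, \, r > 0} \biggl ( r^{4-n} \int_{Q \cap B(x,r)} |f|^p \biggr )^{1/p}.
$$
The Morrey norms $\|F\|_2$, $\|\nabla A\|_2$ and $\|A\|_4$ are invariant under rescaling, so the size of the cube plays no role. The regularity results above rest on the following theorem:

\begin{theorem}
\label{coulomb-thm}
There exist $\varepsilon, C > 0$, depending only on $n$ and $G$, with the following property. If $A$ is an $L^2$ connection near $Q$ with $\|F\|_2 \le \varepsilon$, then there is a $g \in W^{1,2}(Q, G)$ such that $a = A^g$ satisfies
$$
d^*a = 0, \qquad \|\nabla a\|_2 + \|a\|_4 \le C \|F\|_2.
$$
\end{theorem}

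\begin{remark}
For $n = 4$, the theorem implies that every $L^2$ connection is locally gauge equivalent to one of class $W^{1,2}$. In higher dimensions, mollification and Fubini's theorem show that an $L^2$ connection restricts to an $L^2$ connection on almost every leaf of a smooth foliation by four-manifolds. The slicing condition of \cite{PR1} is therefore automatic. The flat case of Theorem \ref{coulomb-thm} is due to Auckly and Kapitanski \cite{AK}.
\end{remark}

The idea of capping off comes from Ivrii's work \cite{Iv} on removable sets for meromorphic functions of finite spherical area, which builds on an argument of Parker and Wolfson \cite{PW}. Ivrii lays a grid over the singular set and selects curves whose cost is controlled by the nearby energy. He moves these curves off the singular set using a lemma of Ntalampekos \cite{Nt}, and replaces the function inside them by small caps. The only error which survives is an integer, the degree, and it vanishes when the energy is small.

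Our construction for connections is loosely analogous, with triangles in place of curves and holonomy in place of length. We record the parallel transport along the edges of a well-chosen grid, discard everything else, and cap off the grid by a smooth connection. Since the holonomies are small, no topological obstruction appears. Only two-dimensional pieces of the original connection are ever examined, which explains both the threshold $n-2$ and the absence of a condition on four-dimensional slices.

Some ingredients have a history of their own. Holonomy around generic triangles is used in \cite{TT}, and the reconstruction of a bundle from lattice data goes back to L\"uscher \cite{Lu} and to Phillips and Stone \cite{PS}. We also rely on the Coulomb gauge for {\em smooth} connections from \cite{MR, TT}.

\section{Preliminaries}

\subsection{Notation}

Matrices carry the Hilbert--Schmidt norm, which is invariant under left and right multiplication by $G$. Implicit constants depend only on $n$ and $G$. Cubes have sides parallel to the axes, and $\avg$ denotes the mean value. We write $[x,y]$ for a segment and $[x,y,z]$ for a solid triangle. Let $\Pi$ be the nearest point projection onto $G$. It is smooth in a neighbourhood of $G$ in the space of matrices, and $\Pi(gM) = g \, \Pi(M)$ for $g \in G$.

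The usual transformation rules hold for $L^2$ connections. Indeed, $dA = F - A \wedge A$ is locally integrable, so the product rule for $d(A^g)$ can be verified by mollifying $A$ and $g$ as matrix-valued objects. It gives $F_{A^g} = g^{-1}F_A \, g$. By bounded approximation, (\ref{eq:ym}) holds for all compactly supported $\varphi \in W^{1,2} \cap L^\infty$. Testing with $g \varphi g^{-1}$ shows that $A^g$ is a Yang--Mills field whenever $A$ is.

\subsection{Parallel transport}

\begin{lemma}
\label{averaging}
If $R$ is a cube of side $s$ and $f \ge 0$ is a Borel function, then
$$
\avg_{x,y \in R} \int_{[x,y]} f \, \lesssim \, s \avg_R f, \qquad
\avg_{x,y,z \in R} \int_{[x,y,z]} f \, \lesssim \, s^2 \avg_R f.
$$
\end{lemma}

\begin{proof}
Fix barycentric coordinates $\lambda_1, \lambda_2, \lambda_3$. One of them is at least $1/3$. Hence if $x, y, z$ are independent and uniform in $R$, the point $\lambda_1 x + \lambda_2 y + \lambda_3 z \in R$ has density at most $3^n/|R|$. Average over the $\lambda_i$ and use that the triangle has area $\lesssim s^2$. Segments are treated in the same way.
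\end{proof}

Let $A \in L^2(R)$ be a $\mathfrak g$-valued 1-form. For almost every pair $x, y$, the form is integrable along $\gamma(t) = x + t(y-x)$. We then define $U_A(x,y) = u(1) \in G$, where $u' = u \, A(\gamma')$ and $u(0) = 1$. For the other pairs we set $U_A = 1$. By Duhamel's formula,
\begin{equation}
\label{eq:duhamel}
|U_A(x,y) - U_B(x,y)| \le \int_{[x,y]} |A - B| \qquad \text{a.e.}
\end{equation}
In view of Lemma \ref{averaging}, the map $A \mapsto U_A$ is continuous from $L^2(R)$ to $L^1(R \times R)$.

\begin{lemma}
\label{recognition}
Let $A, B \in L^2(R)$ and $g: R \to G$ be measurable. The identity
\begin{equation}
\label{eq:conjugate}
U_A(x,y) = g(x) \, U_B(x,y) \, g(y)^{-1}
\end{equation}
holds almost everywhere if and only if $g \in W^{1,2}(R)$ and $A^g = B$.
\end{lemma}

\begin{proof}
A Sobolev map $g$ is absolutely continuous on almost every segment. There, $g(x)^{-1} u(t) g(\gamma(t))$ solves the transport equation for $A^g$. This proves the ``if'' part.

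Conversely, (\ref{eq:conjugate}) and (\ref{eq:duhamel}) give $|g(x) - g(y)| \le \int_{[x,y]} (|A| + |B|)$ almost everywhere. Thus $\| g(\cdot + v) - g \|_{L^2} = O(|v|)$ for almost every $v$, and by continuity for every $v$. Hence $g \in W^{1,2}$, and by the first part, $U_{A^g} = U_B$ almost everywhere. Finally, the transport determines the form. Indeed,
$$
\biggl | U_B(x,y) - 1 - \int_{[x,y]} B \biggr | \le \biggl ( \int_{[x,y]} |B| \biggr )^2,
$$
so $t^{-1}(U_B(x, x+tv) - 1) \to B(x)v$ in $L^1_{\loc}$ as $t \to 0$.
\end{proof}

\subsection{A holonomy estimate}

For a loop $\gamma$, the number $|\hol(\gamma) - 1|$ does not depend on the base point or the frame. If a connection is smooth near a piecewise smooth disk $D$, then
\begin{equation}
\label{eq:stokes}
|\hol(\partial D) - 1| \lesssim \int_D |F|.
\end{equation}
This standard estimate is obtained by sweeping out $D$ by loops: the derivative of the holonomy is an integral of the curvature, multiplied on both sides by unitary matrices. Moreover, the left side of (\ref{eq:stokes}) is subadditive when $D$ is cut in two along an arc, since $|gh - 1| \le |g-1| + |h-1|$.

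The following definition collects all that we will need to know about a connection. A {\em transport} is a Borel map $U: Q \times Q \to G$ such that:
\begin{enumerate}
\item $U(x,x) = 1$ and $U(y,x) = U(x,y)^{-1}$.
\item For every $m \ge 1$ and almost every $(x,y)$, the points $x_k = x + \frac{k}{m}(y-x)$ satisfy $U(x,y) = U(x_0,x_1) \cdots U(x_{m-1},x_m)$.
\end{enumerate}
Its {\em defect} is $\delta(x,y,z) = |U(x,y)U(y,z) - U(x,z)|$. We say that $U$ is {\em dominated} by a function $f \ge 0$ if for every cube $R \subset Q$, of side $s$ say,
\begin{equation}
\label{eq:dominated}
\avg_{x,y,z \in R} \delta(x,y,z) \le s^2 \avg_R f.
\end{equation}

\begin{lemma}
\label{domination}
If $A$ is an $L^2$ connection near $Q$, then $U_A$ is a transport dominated by $C|F|$.
\end{lemma}

\begin{proof}
For smooth $A$, combine (\ref{eq:stokes}) with Lemma \ref{averaging}. In general, let $A_t$ be mollifications of $A$. Then $A_t \to A$ in $L^2(Q)$, so $A_t \wedge A_t \to A \wedge A$ in $L^1(Q)$. Also $dA_t \to dA$ in $L^1(Q)$. Hence $F_{A_t} \to F$ in $L^1(Q)$, and both sides of (\ref{eq:dominated}) pass to the limit.
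\end{proof}

\subsection{Smooth connections}

We will use the following version of Uhlenbeck's gauge theorem. It is proved in \cite[Section 4]{TT} on a cube and in \cite{MR} on a ball. The bound on $\|a\|_4$ comes from the Morrey--Sobolev embedding.

\begin{theorem}[Meyer--Rivi\`ere, Tao--Tian]
\label{smooth-gauge}
If $b$ is a smooth connection on $Q$ and $\|F_b\|_2$ is below a constant depending only on $n$ and $G$, then there is a $k \in W^{1,2}(Q,G)$ such that $a = b^k$ satisfies $d^*a = 0$ and $\|\nabla a\|_2 + \|a\|_4 \lesssim \|F_b\|_2$.
\end{theorem}

\section{Capping off}

Divide $Q$ into cells $Q_i$ of side $h = 1/m$, with centres $c_i$. Two cells {\em touch} if their closures intersect. In particular, each cell touches itself. Suppose we are given elements $U_{ij} \in G$ with $U_{ii} = 1$ and $U_{ji} = U_{ij}^{-1}$. Put
$$
\eta_i = \max |U_{jk}U_{kl} - U_{jl}|,
$$
where $j, k, l$ range over the indices whose centres are within $5h$ of $c_i$ in the sup norm.

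\begin{lemma}[Capping lemma]
\label{capping}
If all the $\eta_i$ are below a constant depending only on $n$ and $G$, then there exist a smooth connection $b$ on $Q$ and a Borel map $t: Q \to G$ such that:

{\em (i)} $|F_b| \lesssim \eta_i / h^2$ on $Q_i$.

{\em (ii)} $|t(x)^{-1} U_b(x,y) \, t(y) - U_{ij}| \lesssim \eta_i$ for almost all $x \in Q_i$, $y \in Q_j$, whenever $Q_i$ and $Q_j$ touch.
\end{lemma}

\begin{proof}
Colour the cells with $K = 6^n$ colours, according to their position modulo 6 in each coordinate. For $0 \le k \le K$, let $V_i^k$ be the open cube with centre $c_i$ and half-side $(3 - k/K)h$. Distinct cubes $V_i^0$ of the same colour are disjoint. Let $\eta(x)$ be the maximum of $|U_{jk}U_{kl} - U_{jl}|$ over the triples with $x \in V_j^0 \cap V_k^0 \cap V_l^0$.

\paragraph{The cocycle.} By induction on $k$, we construct smooth maps $g_{ij}: V_i^k \cap V_j^k \to G$, for all $i, j$ of colour at most $k$, such that $g_{ij}g_{jl} = g_{il}$ and
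\begin{equation}
\label{eq:cocycle}
h^p \, \bigl | \nabla^p (g_{ij} - U_{ij})(x) \bigr | \le C_k \, \eta(x), \qquad p = 0, 1, 2.
\end{equation}
For $k = 1$, take $g_{ii} = 1$. Suppose that stage $k$ is complete, and call the indices of colour at most $k$ {\em old}. For each old $j$, choose $\chi_j \in C_c^\infty(V_j^k)$ with $0 \le \chi_j \le 1$, $\chi_j = 1$ on $V_j^{k+1}$ and $|\nabla^p \chi_j| \lesssim h^{-p}$. For $l$ old and $i$ of colour $k+1$, define
$$
g_{li} = \Pi \Bigl ( \sum_{j \text{ old}} \theta_j \, g_{lj} U_{ji} \Bigr ) \quad \text{on } V_l^{k+1} \cap V_i^{k+1}, \qquad \theta_j = \frac{\chi_j}{\sum_{j'} \chi_{j'}}.
$$
The denominator is at least $\chi_l = 1$. The argument of $\Pi$ differs from $U_{li}$ by
$$
\sum_j \theta_j \bigl [ (g_{lj} - U_{lj}) U_{ji} + (U_{lj}U_{ji} - U_{li}) \bigr ],
$$
which obeys bounds of the form (\ref{eq:cocycle}). Since $\eta$ is small and $\Pi(U_{li}) = U_{li}$, the map $g_{li}$ is well defined and satisfies (\ref{eq:cocycle}) with a larger constant.

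Set $g_{il} = g_{li}^{-1}$ and $g_{ii} = 1$, and restrict the old maps to the smaller cubes. The equivariance of $\Pi$ gives $g_{li} = g_{ll'}g_{l'i}$ for old $l, l'$. As no point lies in two cubes of colour $k+1$, this proves the cocycle identity. The induction stops after $K$ steps, so the final constant depends only on $n$ and $G$.

\paragraph{The connection.} Write $V_i = V_i^K$. This cube contains all the cells that touch $Q_i$, and $\eta \le \eta_i$ on it. Choose $\phi_j \in C_c^\infty(V_j)$ with $0 \le \phi_j \le 1$, $|\nabla \phi_j| \lesssim 1/h$ and $\sum \phi_j = 1$ near $Q$. On the part of $V_i$ near $Q$, put
$$
A_i = - \sum_j \phi_j \, dg_{ij} \, g_{ij}^{-1}.
$$
The cocycle identity gives $A_i^{g_{il}} = A_l$. By (\ref{eq:cocycle}), we have $|A_i| \lesssim \eta_i/h$ and $|F_{A_i}| \lesssim \eta_i/h^2$.

The bundle defined by the $g_{ij}$ is trivial over a cube. Hence there are smooth maps $t_i: V_i \cap Q \to G$ with $t_j = t_i g_{ij}$, and a smooth connection $b$ on $Q$ with $b^{t_i} = A_i$. This proves (i). Let $t = t_i$ on $Q_i$. For $x, y$ as in (ii),
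$$
t_i(x)^{-1} U_b(x,y) \, t_j(y) = U_{A_i}(x,y) \, g_{ij}(y) = U_{ij} + O(\eta_i)
$$
by (\ref{eq:duhamel}) and (\ref{eq:cocycle}).
\end{proof}

\section{Construction of the gauge}

In this section, we show that a transport with small defect is the parallel transport of a Sobolev connection:

\begin{lemma}
\label{main-lemma}
Suppose that $U$ is a transport dominated by $f$, and that $\|f\|_2$ is below a constant depending only on $n$ and $G$. Then there exist a measurable map $g: Q \to G$ and a $\mathfrak g$-valued 1-form $a$ such that
$$
d^*a = 0, \qquad \|\nabla a\|_2 + \|a\|_4 \lesssim \|f\|_2,
$$
and $U(x,y) = g(x) \, U_a(x,y) \, g(y)^{-1}$ almost everywhere.
\end{lemma}

Together with Lemmas \ref{domination} and \ref{recognition}, this implies Theorem \ref{coulomb-thm}. To choose the vertices of the grid, we use the method of conditional expectations:

\begin{lemma}
\label{selection}
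Let $v_i$ be finitely many independent random points, and let $X_\alpha \ge 0$ be bounded Borel functions of these points. Suppose that each $X_\alpha$ depends on at most three of the points, and that each point enters at most $D$ of the functions. Then there is a choice of the $v_i$ for which $X_\alpha \le (2D)^3 \, \mathbb E X_\alpha$ for every $\alpha$.
\end{lemma}

\begin{proof}
Fix the points one at a time. When $v_i$ is fixed, only the conditional expectations of the functions involving $v_i$ can change. By Markov's inequality, each of them grows by a factor exceeding $2D$ with probability at most $1/(2D)$. We can therefore choose $v_i$ so that none of them does. Each function is affected at most three times.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main-lemma}]
Fix $h = 1/m$ with $m \ge 11$, and put
$$
f_i = h^{-n} \int_{Q \cap B(c_i, \, 11\sqrt n \, h)} f.
$$
The Cauchy--Schwarz inequality gives $h^2 f_i \lesssim \|f\|_2$.

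\paragraph{Vertices.} Let $v_i$ be uniformly distributed in $Q_i$. Consider the functions $\delta(v_j,v_k,v_l)$, for the triples of distinct indices which occur in the definition of some $\eta_i$. For touching cells $Q_i$, $Q_j$, consider also
$$
\avg_{x \in Q_i} \delta(x, v_i, v_j) \qquad \text{and} \qquad \avg_{x \in Q_i, \, y \in Q_j} \delta(x, v_j, y).
$$
In each case, the cells involved lie in a cube $R \subset Q$ of side $11h$ which contains $Q_i$. By (\ref{eq:dominated}), each of these functions has expectation $\lesssim h^2 f_i$. (The defect vanishes when two of its arguments coincide.) By Lemma \ref{selection}, we may fix the $v_i$ so that the functions themselves are $\lesssim h^2 f_i$.

\paragraph{Caps.} Set $U_{ij} = U(v_i,v_j)$. Then $\eta_i \lesssim h^2 f_i \lesssim \|f\|_2$, so Lemma \ref{capping} provides $b$ and $t$, with $|F_b| \lesssim f_i$ on $Q_i$. For $r \ge h$,
$$
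\int_{Q \cap B(x,r)} |F_b|^2 \, \lesssim \, \int_{Q \cap B(x,Cr)} f^2 \, \lesssim \, r^{n-4} \|f\|_2^2.
$$
For $r < h$, the left side is $\lesssim r^n h^{-4} \|f\|_2^2 \le r^{n-4} \|f\|_2^2$. Thus
\begin{equation}
\label{eq:morrey-cap}
\|F_b\|_2 \lesssim \|f\|_2.
\end{equation}

\paragraph{Comparison.} For $x \in Q_i$, define $\sigma(x) = U(x,v_i) \, t(x)^{-1}$, and let
$$
e(x,y) = \bigl | U(x,y) - \sigma(x) \, U_b(x,y) \, \sigma(y)^{-1} \bigr |.
$$
If $x \in Q_i$ and $y \in Q_j$ lie in touching cells, Lemma \ref{capping}(ii) shows that
$$
\sigma(x) \, U_b(x,y) \, \sigma(y)^{-1} = U(x,v_i) \, U(v_i,v_j) \, U(v_j,y) + O(\eta_i).
$$
Hence $e(x,y) \lesssim \eta_i + \delta(x,v_i,v_j) + \delta(x,v_j,y)$. By the choice of the vertices,
$$
\iint_{|x-y|_\infty < h} e(x,y) \, dx \, dy \, \lesssim \, \sum_i h^{2n+2} f_i \, \lesssim \, h^{n+2} \int_Q f.
$$
For general $x, y \in Q$, divide $[x,y]$ into $m$ equal parts. Both transports are multiplicative along the segment, so $e(x,y) \le \sum_k e(x_k,x_{k+1})$ almost everywhere. The change of variables $(x,y) \mapsto (x_k,x_{k+1})$ has Jacobian $m^{-n}$. Consequently,
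\begin{equation}
\label{eq:comparison}
\iint_{Q \times Q} e(x,y) \, dx \, dy \, \lesssim \, m \cdot m^n \cdot h^{n+2} \int_Q f \, = \, h \int_Q f.
\end{equation}

\paragraph{Passing to the limit.} In view of (\ref{eq:morrey-cap}), Theorem \ref{smooth-gauge} gives a Coulomb gauge $a_h = b^{k}$ with $\|\nabla a_h\|_2 + \|a_h\|_4 \lesssim \|f\|_2$. Put $g_h = \sigma k$. Along a subsequence, $a_h \to a$ weakly in $W^{1,2}(Q)$ and strongly in $L^2(Q)$. The form $a$ inherits the Coulomb condition and the bounds, and $U_{a_h} \to U_a$ in $L^1(Q \times Q)$. By (\ref{eq:comparison}) and Lemma \ref{recognition}, along a further subsequence,
\begin{equation}
\label{eq:limit}
g_h(x) \, U_a(x,y) \, g_h(y)^{-1} \to U(x,y) \qquad \text{a.e.}
\end{equation}
Choose $x_0$ so that (\ref{eq:limit}) holds at $(x_0,y)$ for almost every $y$. As $G$ is compact, we may assume that $g_h(x_0)$ converges. Then $g_h(y)$ converges for almost every $y$, and by (\ref{eq:limit}), its limit $g$ has the required property.
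\end{proof}

\section{Partial regularity}

Once a Coulomb gauge is available, smoothness follows as in \cite{MR, TT}. We include the short argument.

\begin{lemma}
\label{smoothness}
Let $a$ be a Yang--Mills field in the interior of $Q$ with $d^*a = 0$. If $\|\nabla a\|_2 + \|a\|_4$ is below a constant depending only on $n$ and $G$, then $a$ is smooth there. On each compact subset, its derivatives obey bounds independent of $a$.
\end{lemma}

\begin{proof}
The equations express $\Delta a$ as a polynomial in $a$ and $\nabla a$, with $|\Delta a| \lesssim |a||\nabla a| + |a|^3$. For $B(x,r) \subset Q$, let $M = M(x,r)$ be the supremum of
$$
\Bigl ( s^{4-n} \int_{B(y,s)} |\nabla a|^2 \Bigr )^{1/2} + \Bigl ( s^{4-n} \int_{B(y,s)} |a|^4 \Bigr )^{1/4}
$$
over the balls $B(y,s) \subset B(x,r)$. By H\"older's inequality, $s^{4-n} \int_{B(y,s)} |\Delta a|^{4/3} \lesssim M^{8/3}$ for these balls.

Let $w$ be the Newtonian potential of the restriction of $\Delta a$ to $B(x,r/2)$. A theorem of Adams \cite{Ad} states that, for the Morrey norms $\|\cdot\|_p$ taken over $\R^n$, the Riesz potentials satisfy $\|I_\alpha u\|_q \lesssim \|u\|_p$ whenever $p > 1$ and $1/q = 1/p - \alpha/4 > 0$. With $p = 4/3$, we get $\|\nabla w\|_2 + \|w\|_4 \lesssim M^2$.

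The form $a - w$ is harmonic in $B(x,r/2)$. On $B(x,r/4)$, it is therefore $O(M/r)$ and its gradient is $O(M/r^2)$. For $\theta \le 1/4$, we obtain
$$
M(x,\theta r) \le C \bigl (\theta + M(x,r) \bigr ) M(x,r).
$$
Choosing first $\theta$ and then the smallness constant, we make the right side at most $\theta^{3/4} M(x,r)$. By iteration, $M(x,r) = O(r^{3/4})$ locally uniformly in $x$. Thus $\avg_{B(x,r)} |\Delta a| = O(r^{-3/2})$, which implies that $a$ is locally bounded. Now $|\Delta a| \le C(1 + |\nabla a|)$ locally, and the $L^p$ and Schauder estimates finish the proof.
\end{proof}

Put $\Theta(x,r) = r^{4-n} \int_{B(x,r)} |F|^2$, and write $\iota_v F$ for the contraction of $F$ with a vector $v$. Testing (\ref{eq:stationary}) with radial vector fields gives Price's monotonicity formula \cite{Pr}:
\begin{equation}
\label{eq:price}
\Theta(x,r) - \Theta(x,s) = 4 \int_{B(x,r) \setminus B(x,s)} |y-x|^{2-n} \, |\iota_{y-x} F|^2 \, dy.
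\end{equation}
We denote the limit of $\Theta(x,r)$ as $r \to 0$ by $\Theta(x)$. If $y \in B(x,r/2)$ and $s \le r/2$, then $\Theta(y,s) \le 2^{n-4} \Theta(x,r)$. Hence, on a cube with centre $x$ inscribed in $B(x,r/2)$,
\begin{equation}
\label{eq:small-morrey}
\|F\|_2^2 \lesssim \Theta(x,r).
\end{equation}

\begin{proof}[Proof of Theorem \ref{stationary-thm}]
By Theorem \ref{coulomb-thm} and Lemma \ref{smoothness}, the centre of any cube on which $\|F\|_2$ is small enough is a regular point. If $F \in L^{n/2}_{\loc}$, H\"older's inequality provides such a cube around every point.

If $A$ is stationary, (\ref{eq:small-morrey}) shows that $\Theta(x) \ge \varepsilon_1$ on $S$, for some $\varepsilon_1 = \varepsilon_1(n,G) > 0$. Since $|F|^2$ is locally integrable, $\Theta(x) = 0$ for $\HH^{n-4}$-almost every $x$, see \cite{EG}.
\end{proof}

\section{Removability}

If $\HH^{n-2}(E) = 0$, then almost every 2-plane misses $E$. By the Besicovitch--Federer projection theorem \cite{Ma}, the same is true for purely $(n-2)$-unrectifiable sets of locally finite measure. In both cases, the limit holonomy is trivial for lack of intersection points.

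Conversely, suppose that $A$ extends to $\Omega \setminus S$ with $\HH^{n-4}(S) = 0$. Almost every plane misses $S$, so the limit holonomy is trivial by (\ref{eq:stokes}). Theorems \ref{removability-thm} and \ref{holonomy-thm} will therefore follow from the next lemma and a gluing argument.

\begin{lemma}
\label{local-removability}
Suppose that $E$ has locally finite $\HH^{n-2}$ measure and $A$ is a smooth Yang--Mills connection over $\Omega \setminus E$ with trivial limit holonomy. If $Q \subset \Omega$ and $\|F\|_2$ is below a constant depending only on $n$ and $G$, then the bundle has a smooth section over $\operatorname{int} Q \setminus E$ in which the connection form extends smoothly to $\operatorname{int} Q$.
\end{lemma}

\begin{proof}
Since $\HH^{n-1}(E) = 0$, almost every segment misses $E$. Choose a Borel section of the bundle. Let $U(x,y)$ be the parallel transport along $[x,y]$ expressed in this section, with $U = 1$ if the segment meets $E$. Then $U$ is a transport.

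The plane spanned by three random points has an absolutely continuous distribution. Hence almost every triangle $T = [x,y,z]$ meets $E$ in finitely many interior points, at each of which the limit holonomy is trivial. Surround these points by small circles $\gamma_i \subset T$, and cut the rest of $T$ into disks which miss $E$. By (\ref{eq:stokes}) and subadditivity,
$$
\delta(x,y,z) \le C \int_T |F| + \sum_i |\hol(\gamma_i) - 1|.
$$
The sum tends to zero as the circles shrink. By Lemma \ref{averaging}, $U$ is dominated by $C|F|$.

Lemma \ref{main-lemma} now provides a measurable section $s$ in which the parallel transport of $A$ equals $U_a$ almost everywhere, where $a$ is a small Coulomb connection on $Q$. Consider a cube $R \subset Q \setminus E$, with a smooth section $s_0$ and connection form $A_0$, and write $s = s_0 k$. By Lemma \ref{recognition}, $k \in W^{1,2}(R)$ and $A_0^k = a$. Thus $a$ is a Yang--Mills field in $\operatorname{int} Q \setminus E$.

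A set of finite $\HH^{n-2}$ measure has zero 2-capacity \cite{EG}. Given a test form $\varphi$ in $\operatorname{int} Q$, we can therefore find smooth functions $0 \le \zeta_j \le 1$, equal to $1$ near $E \cap \operatorname{supp} \varphi$, which tend to $0$ in $W^{1,2}$. Applying (\ref{eq:ym}) to $(1-\zeta_j)\varphi$ and letting $j \to \infty$, we see that $a$ is a Yang--Mills field in all of $\operatorname{int} Q$. By Lemma \ref{smoothness}, it is smooth. The equation $dk = ka - A_0 k$ then shows that $s$ is smooth off $E$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{removability-thm} and \ref{holonomy-thm}]
In case (i), the lemma applies on a small cube around each point of $\Omega$. In case (ii), by (\ref{eq:small-morrey}), it applies around each point where $\Theta(x) = 0$. The interiors of these cubes cover $\Omega \setminus S$, where $S \subset E$ is relatively closed and $\HH^{n-4}(S) = 0$.

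Let $s$ and $s' = sk$ be the sections obtained on two overlapping cubes, with smooth connection forms $a$ and $a'$. Off $E$, we have $dk = ka' - ak$. The right side is locally bounded, and almost every line parallel to an axis misses $E$. Hence $k$ extends to a locally Lipschitz map on the overlap, which is smooth by the same equation. The cocycle identities persist by continuity, and define the required extension of the bundle and the connection.
\end{proof}

\section{Minimizers}

In this section, $n \ge 5$. We write points as $(v,w) \in \R^{n-4} \times \R^4$ and put $V = \{w = 0\}$. We first show that the action of minimizers cannot concentrate on $V$. The competitor is a dipole, as in the theory of harmonic maps \cite{BCL}, and we place it by Federer--Fleming averaging.

\begin{lemma}
\label{no-concentration}
There is no sequence of minimizers $A_k$, defined on domains exhausting $\R^n$, such that the measures $|F_{A_k}|^2 dx$ converge weakly to $\theta \, \HH^{n-4}|_V$ with $\theta > 0$.
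\end{lemma}

\begin{proof}
Suppose there is such a sequence, and fix a large number $L$. Implicit constants do not depend on $L$, while $o(1)$ refers to $k \to \infty$ with $L$ fixed.

\paragraph{Flattening.} The shell $T = \{ |v| < L+4, \ 1/4 < |w| < 4 \}$ is simply connected. By (\ref{eq:small-morrey}), Theorem \ref{coulomb-thm} and Lemma \ref{smoothness}, we can cover $\overline T$ by finitely many open cubes, carrying gauges $g_{k,\alpha}$ in which the connection forms tend to $0$ in $C^2$. The transition maps $g_{k,\alpha}^{-1} g_{k,\beta}$ solve the equation $dg = g a_\beta - a_\alpha g$, where $a_\alpha, a_\beta$ are these forms. Along a subsequence, they thus converge in $C^2$ to constants.

These constants define a flat bundle, which is trivial over $T$. After multiplying the $g_{k,\alpha}$ by locally constant maps, the transition maps tend to $1$ on $T$. For a partition of unity $\phi_\alpha$, set
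$$
g_k = \Pi \Bigl ( \sum_\alpha \phi_\alpha \, g_{k,\alpha} \Bigr ) = g_{k,\beta} \, \Pi \Bigl ( \sum_\alpha \phi_\alpha \, g_{k,\beta}^{-1} g_{k,\alpha} \Bigr ).
$$
Then $a_k = A_k^{g_k} \to 0$ in $C^1(T)$. Choose $\chi \in C_c^\infty(T)$ equal to $1$ on $T' = \{ |v| \le L+2, \ 1/2 \le |w| \le 2 \}$. Replace $a_k$ by $(1-\chi) a_k$ and return to the original gauge. We obtain an $L^2$ connection $A_k'$, equal to $A_k$ off $T$, whose curvature $F_k'$ vanishes on $T'$ and satisfies $\int_T |F_k'|^2 = o(1)$.

\paragraph{The dipole.} Let $\tau = |v| - L$ and $P = \{ \tau \le 1, \ |w| \le 1 \}$. Define $\Psi$ to be the identity outside $P$. In $P$, let it preserve the direction of $v$ and act by
$$
(\tau, w) \mapsto
\begin{cases}
(1, \, w/\tau), & \tau \ge |w|, \\
(\tau/|w|, \, w/|w|), & |\tau| \le |w|, \\
(\min(\tau,-1), \, w/|w|), & \tau \le -|w|.
\end{cases}
$$
This map is locally Lipschitz off $Z = \{ w = 0, \ \tau \le 0 \}$, and $|D\Psi| \lesssim 1/\dist(\cdot, Z)$ in $P$. As $Z$ has codimension four, $D\Psi \in L^2(P)$. On the cone $P_+ = \{ |w| < \tau \le 1 \}$, we have $|D\Psi| \lesssim 1/\tau$, so
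\begin{equation}
\label{eq:dipole}
\int_{P_+} |D\Psi|^4 \lesssim L^{n-5}.
\end{equation}
The rest of $P \setminus Z$ is mapped into $\{ |w| = 1, \ \tau \le 1 \}$.

For $|\xi| < 1/4$, let $B_\xi$ be the pullback of $A_k'$ under $x \mapsto \Psi(x) + \xi$. We claim that for almost every $\xi$, the curvature of $B_\xi$ is the pullback of $F_k'$. Indeed, the mollifications of $A_k'$ converge in $L^2_{\loc}$ and their curvatures converge in $L^1_{\loc}$. Since $D\Psi \in L^2(P)$, Fubini's theorem shows that along a subsequence, the same holds for their pullbacks for almost every $\xi$. This gives $B_\xi \in L^2_{\loc}$ and proves the claim off $Z$. The formula extends across $Z$ because $Z$ has zero 2-capacity.

\paragraph{Comparison.} If $x \in P \setminus (P_+ \cup Z)$, then $\Psi(x) + \xi \in T'$. Hence $F_{B_\xi} = 0$ almost everywhere on $P \setminus P_+$. By (\ref{eq:dipole}),
$$
\avg_{|\xi| < 1/4} \int_P |F_{B_\xi}|^2 \, \lesssim \, L^{n-5} \sup_{p \in P} \int_{B(p,1/4)} |F_k'|^2 \, \lesssim \, \theta L^{n-5} + o(1).
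$$
Choose $\xi$ for which $\int_P |F_{B_\xi}|^2$ obeys this bound. Then $B_\xi$ is an $L^2$ connection which agrees with the minimizer $A_k(\cdot + \xi)$ outside a compact set. Therefore,
$$
\int_{P + \xi} |F_{A_k}|^2 \, \le \, \int_P |F_{B_\xi}|^2 + \int_T |F_k'|^2 \, \lesssim \, \theta L^{n-5} + o(1).
$$
However, $P + \xi$ contains $\{ |v| \le L, \ |w| \le 1/2 \}$, so the left side is at least $c \, \theta L^{n-4} - o(1)$ with $c = c(n) > 0$. For large $L$, this is a contradiction.
\end{proof}

It remains to run Federer's dimension reduction. As in \cite{Li, Ti}, we work with the limiting measures.

\begin{proof}[Proof of Theorem \ref{minimizer-thm}]
Suppose that $\HH^s(S) > 0$ for some $s > n-5$. By Egorov's theorem, there is a compact set $K \subset S$ with $0 < \HH^s(K) < \infty$ on which $\Theta(x,r) \to \Theta(x)$ uniformly. At almost every point of $K$, the upper density of $K$ with respect to the Hausdorff content $\HH^s_\infty$ is positive. Take such a point to be the origin, and choose $r_k \to 0$ so that the sets $K_k = r_k^{-1} K \cap \overline{B(0,1)}$ have content bounded below.

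A Hausdorff limit of the $K_k$ has positive content, so it does not lie in a subspace of dimension $n-5$. Passing to a subsequence, we find points $x_k^1, \dots, x_k^{n-4} \in K_k$ which converge to linearly independent vectors. After a rotation, these vectors span $V$. Set $x_k^0 = 0$.

Let $A_k$ be the pullback of $A$ under $x \mapsto r_k x$, and let $F_k$ be its curvature. By monotonicity, the $F_k$ are bounded in $L^2_{\loc}(\R^n)$. We may thus assume that $|F_k|^2 dx$ converges weakly to a measure $\mu$, which is non-zero because $\Theta(0) \ge \varepsilon_1$. By (\ref{eq:price}) and the uniform convergence on $K$,
$$
\iota_{y - x_k^j} F_k(y) \to 0 \quad \text{in } L^2_{\loc}, \qquad j = 0, 1, \dots, n-4.
$$
Consequently, $\iota_y F_k \to 0$ and $\iota_e F_k \to 0$ in $L^2_{\loc}$ for every $e \in V$. Testing (\ref{eq:stationary}) with $X = \phi(y) e$ and $X = \phi(y) y$, where $\phi \in C_c^\infty(\R^n)$, we obtain
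$$
\int \partial_e \phi \, d\mu = 0, \qquad \int \bigl ( (n-4)\phi + y \cdot \nabla \phi \bigr ) \, d\mu = 0.
$$
The first identity says that $\mu = \HH^{n-4} \times \nu$ for a locally finite measure $\nu$ on $\R^4$. The second then says that $\nu$ is invariant under dilations, so it is a point mass at the origin. This contradicts Lemma \ref{no-concentration}.
\end{proof}

\end{document}
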